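\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\numberwithin{equation}{section}

\newtheorem*{main}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{claim}[thm]{Claim}

\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Mat}{\mathbf{M}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rank}{\operatorname{rank}}
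\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Elementary equivalence and free products]{Free products of $\rm II_1$ factors do not preserve elementary equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be the hyperfinite $\rm II_1$ factor and let $S$ be a $\rm II_1$ factor with separable predual which is elementarily equivalent to $R$. We prove that $S*S$ is elementarily equivalent to $R*R$ only when $S$ is isomorphic to $R$. In particular, Sela's preservation theorem for free products of groups fails for tracial von Neumann algebras. The proof rests on a description of the representations of Kazhdan groups in ultrapowers of free group factors whose relative commutant is a factor.
\end{abstract}

\maketitle

\section{Introduction}

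Two tracial von Neumann algebras $M$ and $N$ are \textit{elementarily equivalent}, written $M\equiv N$, if every sentence of continuous first order logic takes the same value in both \cite{FHS14a}. By the Keisler--Shelah theorem, this happens exactly when $M^\omega\cong N^\omega$ for some ultrafilter $\omega$. The \textit{preservation problem for free products} asks whether
\begin{equation}\label{problem}
	M_1\equiv N_1 \ \text{ and }\ M_2\equiv N_2 \quad \Longrightarrow \quad M_1*M_2\equiv N_1*N_2 .
\end{equation}
For groups the question goes back to R.\ Vaught, and Z.\ Sela answered it affirmatively \cite{Se10}. We refer to \cite{GH23} for background on the model theory of tracial von Neumann algebras.

A good deal is now known about elementary equivalence in this setting:
\begin{itemize}
	\item It is preserved by direct integrals and by tensoring with a type I algebra \cite{FG23};

	\item It has continuum many classes among $\rm II_1$ factors \cite{BCI15}, and more than one among factors without property Gamma \cite{CIK22};

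	\item It can be studied by deformation/rigidity theory inside ultraproducts. In this way Peterson \cite{Pe26} proved that $\rL(\SL_3(\Z))\not\equiv \rL(\F_2)$ and obtained a Bass--Serre type rigidity theorem for ultraproducts.
\end{itemize}
To our knowledge, \eqref{problem} has remained undecided. In this paper, we show that it fails already for the hyperfinite $\rm II_1$ factor $R$, and that it fails for \textit{every} other separable model of the theory of $R$.

Part of our argument has a parallel in work of Houdayer and Isono \cite{HI20}. To compute the bicentralizer of a $q$-deformed Araki--Woods algebra $M$, they apply second quantization to the ultrapower of the underlying representation and get an algebra lying between $M$ and $M^\omega$. The ultrapower of the input provides a new non-amenable piece, and a commutant lemma confines everything that commutes with this piece. For free products the analogue of their intermediate algebra is
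	$$ M*N\subset M^\omega*N^\omega\subset (M*N)^\omega ,$$
and our non-amenable piece is a representation of $\SL_3(\Z)$ in $M^\omega$ whose relative commutant is a factor. The new point is a dichotomy. Either the commutant of this representation in $(M*N)^\omega$ is confined to $M^\omega$, or the representation lives irreducibly in an ultraproduct of matrix subalgebras of $M$. The second alternative depends on $M$ itself and not only on its theory, and so the free product is able to detect hyperfiniteness.

\begin{main}
	Let $S$ be a $\rm II_1$ factor such that $S\equiv R$ and let $N$ be any tracial von Neumann algebra. If $S*N$ is elementarily equivalent to an interpolated free group factor $\rL(\F_r)$, $1<r\leq\infty$, then $S$ is hyperfinite.
\end{main}

\begin{maincor}
	Let $S\equiv R$ be a $\rm II_1$ factor and let $N\neq\C$ be a hyperfinite tracial von Neumann algebra, both with separable predual. Then
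	$$ S*S\equiv R*R \quad\Longleftrightarrow\quad S*N\equiv R*N \quad\Longleftrightarrow\quad S\cong R .$$
In particular, \eqref{problem} fails for $\rm II_1$ factors with separable predual. Moreover, $R^\omega*R^\omega\not\equiv R*R$ for any free ultrafilter $\omega$ on $\N$.
\end{maincor}

Along the way, we describe all representations of Kazhdan groups in $\rL(\F_n)^\omega$ with factorial relative commutant (Theorem \ref{structure}). Several ingredients come from earlier work. Lemma \ref{key2} uses Popa's malleable deformation \cite{Po06} inside an ultrapower, in the spirit of \cite{Pe26}, and we claim no novelty for its consequence that such a commutant cannot be trivial. Producing factorial commutants in $R^\omega$ from finite dimensional representations of $\SL_3(\Z)$ is an idea of Popa (see \cite{Po14}, and \cite{FJP23} for related uses of expanders in model theory). Almost invariant finite rank projections go back to Connes \cite{Co76}, and our use of a projection of minimal rank is reminiscent of Kun's decomposition of sofic approximations into expanders \cite{Ku16}.

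{
  \hypersetup{linkcolor=black}
  \tableofcontents
}

\section{Preliminaries}

All embeddings and free products are trace preserving. We write $\tr$ for the normalized trace on $\Mat_m=\Mat_m(\C)$, and $\|\cdot\|_{\HS}$, $\|\cdot\|_{\Tr}$ for the Hilbert--Schmidt and trace norms.

\subsection*{Ultraproducts and elementary equivalence}

From now on, $\omega$ is a countably incomplete ultrafilter on a set $I$. This means that there are $\varepsilon_i>0$ with $\lim_{i\to\omega}\varepsilon_i=0$. All limits in $i$ are taken along $\omega$. A statement holds for \textit{almost every} $i$ if it holds on a set belonging to $\omega$, and we freely discard the other indices. The tracial ultraproduct of $(M_i)_i$ is denoted by $\prod_\omega M_i$, and its elements by $(x_i)_\omega$. Unitaries lift to unitaries and projections lift to projections.

We have $M\equiv M^\omega$, and $M\equiv N$ if and only if $M^\omega\cong N^\omega$ for some $\omega$ \cite[Section 5]{BBHU08}. If $M_1\equiv N_1$ and $M_2\equiv N_2$, then one $\omega$ serves for both pairs. Indeed, choose $\omega_1$ for the first pair and $\omega_2$ for the pair $M_2^{\omega_1}\equiv N_2^{\omega_1}$, and use that an iterated ultrapower is an ultrapower. One more iteration along a free ultrafilter on $\N$ ensures countable incompleteness.

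A \textit{matrix subfactor} of a $\rm II_1$ factor $M$ is a unital subalgebra $B\cong \Mat_m$. Then $M=B\otimes(B'\cap M)$, and $E_B(x)$ lies in the closed convex hull of $\{vxv^*\mid v\in\cU(B'\cap M)\}$. Hence for matrix subfactors $B_i\subset M$,
\begin{equation}\label{bicommutant}
	\Big(\prod\nolimits_\omega (B_i'\cap M)\Big)'\cap M^\omega=\prod\nolimits_\omega B_i .
\end{equation}
We call $M$ \textit{hyperfinite} if each finite subset is arbitrarily $\|\cdot\|_2$-close to some matrix subfactor. When $M_*$ is separable, this is equivalent to $M\cong R$ \cite{MvN43}.

Let $e,f$ be projections of the same finite trace in a semifinite factor and let $X=eXf$ be a contraction. Extending the polar part of $X$, and using $(1-s)^2\leq 1-s^2$ on $[0,1]$, we get a partial isometry $W$ such that
\begin{equation}\label{polar}
	WW^*=e,\qquad W^*W=f,\qquad \|W-X\|_2^2\leq \Tr(f)-\|X\|_2^2 .
\end{equation}

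\subsection*{Property (T)}

Throughout, $\Gamma$ is a countable group with property (T). We fix a finite symmetric generating set $F\subset\Gamma$ and $\kappa\geq1$ such that for every unitary representation $\rho$ and every vector $\xi$,
\begin{equation}\label{T}
	\|\xi-P\xi\|\leq\kappa\max_{g\in F}\|\rho(g)\xi-\xi\| ,
\end{equation}
where $P$ is the projection onto the invariant vectors \cite{BHV08}. Recall that $P\xi$ belongs to the closed convex hull of $\rho(\Gamma)\xi$. By a \textit{representation of $\Gamma$ in} a tracial von Neumann algebra $Q$ we mean a homomorphism $\pi\colon\Gamma\to\cU(Q)$. We put $C(\pi):=\pi(\Gamma)'\cap Q$ and say that $\pi$ is \textit{irreducible in $Q$} if $C(\pi)=\C$.

The first lemma is standard.

\begin{lem}\label{local rigidity}
	Let $\pi,\pi'$ be representations of $\Gamma$ in $Q$ such that $C(\pi)$ and $C(\pi')$ are factors. If $\max_{g\in F}\|\pi(g)-\pi'(g)\|_2<1/\kappa$, then $\pi$ and $\pi'$ are conjugate by a unitary of $Q$.
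\end{lem}
\begin{proof}
	Apply \eqref{T} to $\rho(g)\xi=\pi(g)\xi\pi'(g)^*$ on $\rL^2(Q)$ and to the vector $1$. We get a nonzero $x\in Q$ with $\pi(g)x=x\pi'(g)$ for all $g$. Let $v$ be a maximal intertwining partial isometry. If $v$ is not a unitary, then $e:=1-vv^*\in C(\pi)$ and $f:=1-v^*v\in C(\pi')$ are both nonzero. Since $xx^*$ belongs to the factor $C(\pi)$, there is $c\in C(\pi)$ with $ecx\neq0$. In the same way there is $c'\in C(\pi')$ with $ecxc'f\neq0$. The polar part of this intertwiner can be added to $v$, which contradicts maximality.
\end{proof}

In the next lemma the $\sigma_i$ are only approximate representations, so \eqref{T} cannot be applied to them directly.

\begin{lem}\label{gap}
	Let $\sigma=(\sigma_i)_\omega$ be an irreducible representation of $\Gamma$ in $\prod_\omega\Mat_{m_i}$, with all $\sigma_i(g)$ unitary. Let $(Q_i,\Tr_i)$ be semifinite von Neumann algebras and let $Y_i\in\Mat_{m_i}\otimes Q_i$ be selfadjoint. Assume that $(\id\otimes\Tr_i)(Y_i^2)\leq c$ for some constant $c$, and that $\lim_i\|[\sigma_i(g)\otimes1,Y_i]\|_2=0$ for all $g\in F$, where $\|\cdot\|_2$ refers to $\tr\otimes\Tr_i$. Then
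	$$\lim_i\|Y_i-1\otimes(\tr\otimes\id)(Y_i)\|_2=0 .$$
\end{lem}
\begin{proof}
	Put $\Phi_i:=\frac12\big(\id+|F|^{-1}\sum_{g\in F}\Ad\sigma_i(g)\big)$. By \eqref{T}, the operator $(\Phi_i)_\omega$ has norm at most $\lambda:=1-(4|F|\kappa^2)^{-1}<1$ on $\rL^2(\prod_\omega\Mat_{m_i})\ominus\C$. Fix $n\in\N$ and regard $\Psi_i:=\Phi_i^n-\tr(\cdot)1$ as a map from the C$^*$-algebra $\Mat_{m_i}$ to the Hilbert space $\rL^2(\Mat_{m_i})$. Evaluating at norming elements, we see that $\lim_i\|\Psi_i\|\leq\lambda^n$.

The noncommutative little Grothendieck inequality \cite[Appendix]{Ha85} states that any bounded linear map $\Psi$ from a C$^*$-algebra to a Hilbert space satisfies
	$$\sum_\beta\|\Psi(y_\beta)\|^2\leq\|\Psi\|^2\Big(\Big\|\sum_\beta y_\beta^*y_\beta\Big\|+\Big\|\sum_\beta y_\beta y_\beta^*\Big\|\Big).$$
Expand $Y_i=\sum_\beta y_\beta\otimes f_\beta$ along an orthonormal basis of $\rL^2(Q_i)$ made of selfadjoint vectors. The $y_\beta$ are selfadjoint and $\sum_\beta y_\beta^2\leq c$, so $\lim_i\|(\Psi_i\otimes\id)(Y_i)\|_2^2\leq2c\lambda^{2n}$. On the other hand $\lim_i\|(\Phi_i^n\otimes\id)(Y_i)-Y_i\|_2=0$. It remains to let $n\to\infty$.
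\end{proof}

\subsection*{Free products and free group factors}

The decomposition of a free product into reduced words gives Hilbert spaces $\cL,\cL'$ such that
\begin{equation}\label{coarse}
\begin{split}
	\rL^2(M*N)\ominus\rL^2(M)&\cong\rL^2(M)\otimes\cL\otimes\rL^2(M)\quad\text{as $M$-$M$-bimodules},\\
	\rL^2(M*N)&\cong\rL^2(M)\otimes\cL'\otimes\rL^2(N)\quad\text{as $M$-$N$-bimodules}.
\end{split}
\end{equation}
We also need the following classical facts.
\begin{itemize}
	\item[(F1)] $\rL(\F_r)^t\cong\rL(\F_{1+(r-1)/t^2})$ for $1<r\leq\infty$ and $t>0$ \cite{VDN92,Dy94,Ra94}.

	\item[(F2)] If $N\neq\C$ is a hyperfinite tracial von Neumann algebra with separable predual, then $R*N$ is an interpolated free group factor \cite{Dy93}.

	\item[(F3)] If $n\in\{2,3,\ldots,\infty\}$ and $a,b$ are two of the free generators, then $\|y-\tau(y)\|_2\leq14\max(\|[a,y]\|_2,\|[b,y]\|_2)$ for all $y\in\rL(\F_n)$ \cite{MvN43}.

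	\item[(F4)] If $M=\rL(\F_n)$ with $n$ as in (F3), there is a pointwise $\|\cdot\|_2$-continuous path $(\alpha_t)_{t\in[0,1]}$ of automorphisms of $M*M$ such that $\alpha_0=\id$ and $\alpha_1$ maps the first copy of $M$ onto the second. It is obtained by rotating two free semicircular systems into each other \cite{VDN92,Po06}.
\end{itemize}

\section{F{\o}lner families and ultraproducts}\label{section:Folner}

In this section, we isolate the only obstruction to a commutant lemma in $(M*N)^\omega$. Let $M$ be a $\rm II_1$ factor and let $\pi$ be a representation of $\Gamma$ in $M^\omega$. We fix unitaries $u_i(g)\in M$ with $\pi(g)=(u_i(g))_\omega$.

Let $M$ act on $K:=\rL^2(M)\otimes\ell^2$ by left multiplication on the first leg. For a positive trace class operator $T$ on $K$, define $d(T)\in\rL^1(M)_+$ by $\tau(d(T)x)=\Tr(Tx)$ for $x\in M$. The map $d$ preserves the order, commutes with conjugation by $\cU(M)$, and satisfies $\|d(T)-d(T')\|_1\leq\|T-T'\|_{\Tr}$. Put
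\begin{align*}
	\cD&:=\{\xi\geq0\text{ Hilbert--Schmidt on }K\mid d(\xi^2)\leq1\}\\
	&\phantom{:}=\{\xi\geq0\mid\|x\xi\|_{\HS}\leq\|x\|_2\text{ for all }x\in M\}.
\end{align*}
This is a closed convex subset of the Hilbert--Schmidt unit ball, stable under conjugation by $\cU(M)$.

\begin{df}
	A family $(\xi_i)_i$ in $\cD$ is \textit{almost invariant} if $\lim_i\|[u_i(g),\xi_i]\|_{\HS}=0$ for all $g\in\Gamma$. It is a \textit{F{\o}lner family} for $\pi$ if in addition $\lim_i\|\xi_i\|_{\HS}>0$.
\end{df}

By the second description of $\cD$, these notions do not depend on the lifts $u_i(g)$.

\begin{example}
	Assume that $\pi(\Gamma)\subset\prod_\omega B_i$ for matrix subfactors $B_i\cong\Mat_{m_i}$ of $M$. The projection $p_i$ onto $\rL^2(B_i)\otimes\delta_1$ commutes with $B_i$ and $d(p_i)=m_i^2$. Thus $(m_i^{-1}p_i)_i$ is a F{\o}lner family.
\end{example}

We will use two operations. First, let $f\colon[0,\infty)\to[0,\infty)$ be $1$-Lipschitz with $f(0)=0$. For $\xi\in\cD$ we have $f(\xi)^2\leq\xi^2$, and the functional calculus by $f$ is $1$-Lipschitz for $\|\cdot\|_{\HS}$. Therefore
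\begin{equation}\label{Lipschitz}
	f(\xi)\in\cD\quad\text{and}\quad\|[u,f(\xi)]\|_{\HS}\leq\|[u,\xi]\|_{\HS}\quad\text{for all }u\in\cU(M).
\end{equation}
Second, let $\eta$ be a Hilbert--Schmidt operator from some Hilbert space to $K$ and put $\xi:=(\eta\eta^*)^{1/2}$. If $u$ is a unitary on $K$ and $v$ is a unitary on the domain of $\eta$, the Powers--St{\o}rmer inequality \cite{PS70} gives
\begin{equation}\label{PS}
	\|[u,\xi]\|_{\HS}^2\leq\|u\eta\eta^*u^*-\eta\eta^*\|_{\Tr}\leq2\|\eta\|_{\HS}\|u\eta v-\eta\|_{\HS}.
\end{equation}

\begin{lem}\label{vectors}
	Let $\cL$ be a Hilbert space, let $v_i(g)$ be unitaries on $\cL$ and let $\eta_i\in\rL^2(M)\otimes\cL$. Assume that $\|(x\otimes1)\eta_i\|\leq c\|x\|_2$ for all $x\in M$ and some constant $c$, that $\lim_i\|\eta_i\|>0$, and that
	$$\lim_i\|(u_i(g)\otimes v_i(g))\eta_i-\eta_i\|=0\quad\text{for all }g\in\Gamma.$$
Then $\pi$ has a F{\o}lner family.
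\end{lem}
\begin{proof}
	View $\eta_i$ as a Hilbert--Schmidt operator from $\overline{\cL}$ to $\rL^2(M)\otimes\delta_1\subset K$. Then $\xi_i:=c^{-1}(\eta_i\eta_i^*)^{1/2}$ belongs to $\cD$, has norm $c^{-1}\|\eta_i\|$, and is almost invariant by \eqref{PS}.
\end{proof}

The following theorem plays the role of \cite[Theorem 3.4 and Lemma 4.1]{HI20}.

\begin{thm}\label{commutant}
	For any tracial von Neumann algebra $N$, there are canonical inclusions
	$$M*N\subset M^\omega*N^\omega\subset(M*N)^\omega .$$
If $\pi$ has no F{\o}lner family, then $\pi(\Gamma)'\cap(M*N)^\omega=\pi(\Gamma)'\cap M^\omega$.
\end{thm}
\begin{proof}
	Centered elements lift to centered elements, so $M^\omega$ and $N^\omega$ are free in $(M*N)^\omega$. Let $(y_i)_\omega\in(M*N)^\omega$ commute with $\pi(\Gamma)$, with $\|y_i\|\leq1$, and put $\eta_i:=y_i-E_M(y_i)$. Then $\|x\eta_i\|_2\leq2\|x\|_2$ for $x\in M$, and $\lim_i\|u_i(g)\eta_iu_i(g)^*-\eta_i\|_2=0$. By the first line of \eqref{coarse} and Lemma \ref{vectors}, we must have $\lim_i\|\eta_i\|_2=0$.
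\end{proof}

We will apply this to the following representations.

\begin{lem}\label{hyperfinite}
	For any finite subset $X\subset R^\omega$, there is a representation $\pi$ of $\SL_3(\Z)$ in $R^\omega$ such that $C(\pi)\cong R^\omega$ and $X$ commutes with $C(\pi)$.
\end{lem}
\begin{proof}
	The group $\SL_3(\Z)$ has property (T). For each prime $p$ it acts $2$-transitively on the proj*ective plane over $\Z/p\Z$, so it has an irreducible unitary representation of dimension $k=p^2+p$.

Lift $X$ to finite sets $X_i\subset R$. Fix $i$ and choose a matrix subfactor $B\cong\Mat_l$ such that $X_i$ is within $\varepsilon_i$ of $B$. Write $k=lm+j$ with $0\leq j<l$, and take a projection $f\in B'\cap R$ of trace $lm/k$. Then $Bf$ is contained in a copy of $\Mat_{lm}$ with unit $f$, and this copy is a corner of a matrix subfactor $A_i\cong\Mat_k$ of $R$. Since $\|b-bf\|_2\leq\|b\|\sqrt{l/k}$ for $b\in B$, the set $X_i$ is within $2\varepsilon_i$ of $A_i$ once $p$ is large. Thus $X\subset\prod_\omega A_i$.

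Let $\pi_i\colon\SL_3(\Z)\to\cU(A_i)$ be irreducible and put $\pi:=(\pi_i)_\omega$. Applying \eqref{T} to $\Ad\pi_i$ on $\rL^2(R)$, we get $C(\pi)=\prod_\omega(A_i'\cap R)$. This algebra commutes with $X$ and is isomorphic to $R^\omega$.
\end{proof}

\section{Two key lemmas}

We keep the notation $M$, $\pi$, $u_i(g)$, $K$, $\cD$ of Section \ref{section:Folner}, and we assume throughout this section that $C(\pi)=\pi(\Gamma)'\cap M^\omega$ is a factor.

\subsection*{A lemma for matrix subfactors}

Our first goal is to turn a F{\o}lner family into matrix subfactors. We begin by using factoriality to increase the norm of a F{\o}lner family at no cost in rank. This is the reason for the infinite multiplicity in $K$.

\begin{lem}\label{spreading}
	For any F{\o}lner family $(\xi_i)_i$, there is a F{\o}lner family $(\xi_i')_i$ such that $\rank\xi_i'\leq\rank\xi_i$ and $\lim_i\|\xi_i'\|_{\HS}=1$.
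\end{lem}
\begin{proof}
	Put $a_i:=d(\xi_i^2)$ and $a:=(a_i)_\omega$. We have $0\leq a_i\leq1$ and
	$$\|u_i(g)a_iu_i(g)^*-a_i\|_1\leq2\|[u_i(g),\xi_i]\|_{\HS},$$
so $a$ is a nonzero positive element of $C(\pi)$. As $C(\pi)$ is a finite factor, there are $w_1,\ldots,w_n\in C(\pi)$ with $\sum_jw_jaw_j^*=1$. Choose bounded lifts $w_{j,i}$ and put $b_i:=\sum_jw_{j,i}a_iw_{j,i}^*$, so that $(b_i)_\omega=1$. Multiplying the lifts on the left by $\max(b_i,1)^{-1/2}$, we may assume that $b_i\leq1$.

Take isometries $s_1,\ldots,s_n\in\B(\ell^2)$ with orthogonal ranges, and define
	$$W_i:=\sum_jw_{j,i}\otimes s_j,\qquad\xi_i':=(W_i\xi_i^2W_i^*)^{1/2}.$$
Then $\rank\xi_i'\leq\rank\xi_i$ and $d((\xi_i')^2)=b_i$. Hence $\xi_i'\in\cD$ and $\|\xi_i'\|_{\HS}^2=\tau(b_i)\to1$. Finally,
	$$\|[u_i(g),W_i\xi_i]\|_{\HS}\leq\sum_j\|[u_i(g),w_{j,i}]\|_2+\|W_i\|\,\|[u_i(g),\xi_i]\|_{\HS}\to0 ,$$
and $(\xi_i')_i$ is almost invariant by \eqref{PS}.
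\end{proof}

Property (T) now gives a F{\o}lner family of nearly minimal rank, and minimality forces it to be a multiple of a projection.

\begin{lem}\label{minimal}
	Assume that $\pi$ has a F{\o}lner family. Then there are projections $p_i$ on $K$, of finite rank $m_i\geq1$, with the following properties:
\begin{itemize}
	\item[$\rm(i)$] $d(p_i)\leq5m_i$ and $\lim_i\|m_i^{-1}d(p_i)-1\|_1=0$;
	\item[$\rm(ii)$] $\lim_im_i^{-1/2}\|[u_i(g),p_i]\|_{\HS}=0$ for all $g\in\Gamma$;
	\item[$\rm(iii)$] every F{\o}lner family $(\xi_i)_i$ satisfies $\rank\xi_i\geq2m_i/3$ for almost every $i$.
\end{itemize}
\end{lem}
\begin{proof}
	Let $k_i$ be the least rank of an operator $\xi\in\cD$ such that
\begin{equation}\label{good}
	\|\xi\|_{\HS}\geq\frac12\quad\text{and}\quad\max_{g\in F}\|[u_i(g),\xi]\|_{\HS}\leq\frac1{16\kappa}.
\end{equation}
By Lemma \ref{spreading}, and by \eqref{Lipschitz} with $f(s)=(s-t)_+$ for small $t>0$, the number $k_i$ is finite for almost every $i$. Lemma \ref{spreading} also shows that
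\begin{equation}\label{lower}
	\text{every F{\o}lner family satisfies $\rank\xi_i\geq k_i$ for almost every $i$.}
\end{equation}

\begin{claim}
	There is a F{\o}lner family whose $i$-th member has rank at most $3k_i/2$.
\end{claim}
\begin{proof}[Proof of Claim]
	Let $\cD_\omega$ be the set of classes of families from $\cD$ in the Hilbert space ultrapower of the Hilbert--Schmidt class. It is convex. It is also closed, being an ultrapower of a complete metric space. For $\xi\in\cD$ and $u,u'\in\cU(M)$ we have $\|u\xi u^*-u'\xi u'^*\|_{\HS}\leq2\|u-u'\|_2$. Hence $g\mapsto(\Ad u_i(g))_\omega$ is a genuine unitary representation of $\Gamma$ on the closed span of $\cD_\omega$, and it preserves $\cD_\omega$.

Choose $\xi_i\in\cD$ of rank $k_i$ satisfying \eqref{good}. By \eqref{T}, there is an invariant vector in $\cD_\omega$ within $1/16$ of $(\xi_i)_\omega$. In other words, there is an almost invariant family $(\zeta_i)_i$ in $\cD$ such that $\|\zeta_i-\xi_i\|_{\HS}\leq\delta:=1/8$ for almost every $i$.

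Let $\lambda_1\geq\lambda_2\geq\cdots$ be the eigenvalues of $\zeta_i$. Since $\xi_i$ has rank $k_i$, we have $\sum_{j>k_i}\lambda_j^2\leq\delta^2$. Put $t:=\delta\sqrt{2/k_i}$ and $\zeta_i':=(\zeta_i-t)_+$. At most $\delta^2/t^2=k_i/2$ indices $j>k_i$ satisfy $\lambda_j>t$, so $\rank\zeta_i'\leq3k_i/2$. Moreover $\|\zeta_i-\zeta_i'\|_{\HS}^2\leq k_it^2+\delta^2=3\delta^2$, whence
	$$\|\zeta_i'\|_{\HS}\geq\tfrac12-(1+\sqrt3)\delta>\tfrac1{10}.$$
By \eqref{Lipschitz}, $(\zeta_i')_i$ is a F{\o}lner family.
\end{proof}

By the claim, Lemma \ref{spreading} and \eqref{lower}, there is a F{\o}lner family $(\xi_i)_i$ with $\|\xi_i\|_{\HS}\to1$ and $k_i\leq\rank\xi_i\leq3k_i/2$. Let $t_i>0$ be the $k_i$-th largest eigenvalue of $\xi_i$, counted with multiplicity, and put
	$$f_i(s):=(s-t_i)_+,\qquad h_i(s):=\min(s,t_i-s)_+ .$$
By \eqref{Lipschitz}, the families $(f_i(\xi_i))_i$ and $(h_i(\xi_i))_i$ are almost invariant. Their ranks are at most $k_i-1$ and $k_i/2$ respectively, so their norms tend to $0$ by \eqref{lower}.

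Let $p_i:=1_{(t_i/2,\infty)}(\xi_i)$ and $m_i:=\rank p_i\leq3k_i/2$. Since $|\xi_i-t_ip_i|=f_i(\xi_i)+h_i(\xi_i)$, we get $\|\xi_i-t_ip_i\|_{\HS}\to0$. In particular $t_i^2m_i\to1$, and (ii) follows. The inequality $t_i^2p_i\leq4\xi_i^2$ gives $d(p_i)\leq4t_i^{-2}\leq5m_i$ for almost every $i$. Also $\|t_i^2p_i-\xi_i^2\|_{\Tr}\to0$ and $\|1-d(\xi_i^2)\|_1=1-\|\xi_i\|_{\HS}^2\to0$. This proves (i), and (iii) follows from \eqref{lower}.
\end{proof}

Here is the first key lemma.

\begin{lem}\label{key1}
	Assume that $\pi$ has a F{\o}lner family. Then there are matrix subfactors $B_i\subset M$ such that
	$$\pi(\Gamma)\subset\prod\nolimits_\omega B_i\quad\text{and}\quad C(\pi)=\prod\nolimits_\omega(B_i'\cap M).$$
\end{lem}
\begin{proof}
	Take $p_i$ and $m_i$ as in Lemma \ref{minimal}, and let $V_i\colon\C^{m_i}\to K$ be an isometry with range $p_iK$. By (ii) and \eqref{polar} applied to $V_i^*u_i(g)V_i$, there are unitaries $\sigma_i(g)\in\Mat_{m_i}$ such that
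\begin{equation}\label{intertwine}
	\lim_im_i^{-1/2}\|u_i(g)V_i-V_i\sigma_i(g)\|_{\HS}=0\quad\text{for all }g\in\Gamma.
\end{equation}
By (i), we have $m_i^{-1/2}\|xV_i\|_{\HS}\leq\sqrt5\|x\|_2$ for $x\in M$. Taking $x=u_i(gh)-u_i(g)u_i(h)$ and using \eqref{intertwine}, we see that $\sigma:=(\sigma_i)_\omega$ is a representation of $\Gamma$ in $\prod_\omega\Mat_{m_i}$.

This representation is irreducible. Otherwise $C(\sigma)$ contains a projection $(q_i)_\omega$ of trace in $(0,1/2]$, where each $q_i$ is a projection. Then $((5m_i)^{-1/2}V_iq_iV_i^*)_i$ is a F{\o}lner family by (i) and \eqref{intertwine}. Its rank $m_i\tr(q_i)$ is less than $2m_i/3$ for almost every $i$, contrary to (iii).

We next use $V_i$ to move $\Mat_{m_i}$ into $M$. We drop the index $i$, and all limits are along $\omega$. Write $V\delta_a=\sum_lx_{a,l}\otimes\delta_l$ with $x_{a,l}\in\rL^2(M)$. Then $d(p)=\sum_{a,l}x_{a,l}x_{a,l}^*$, so the row
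	$$X:=m^{-1/2}(x_{a,l})_{1\leq a\leq m,\ l\in\N}$$
has entries in $M$ and is bounded, with $XX^*=m^{-1}d(p)$. We regard it as an off-diagonal element of the factor $M\ovt\B(\C\oplus(\C^m\otimes\ell^2))$, equipped with the trace $\tau\otimes\Tr$. The two diagonal corners are $M$ and $\Mat_m\otimes Q$, where $Q:=M\ovt\B(\ell^2)$. On the second corner the trace is $\tr\otimes\Tr_Q$ with $\Tr_Q:=m(\tau\otimes\Tr)$. The equality $V^*V=1$ and \eqref{intertwine} read
	$$(\id\otimes\Tr_Q)(X^*X)=1,\qquad\|u(g)X-X(\sigma(g)\otimes1)\|_2\to0 .$$
Replace $X$ by $\max(XX^*,1)^{-1/2}X$. By (i), this changes $X$ by an amount which tends to $0$ in $\|\cdot\|_2$. Now $X$ is a contraction, $\tau(XX^*)\to1$, and $Y:=X^*X$ satisfies
	$$(\id\otimes\Tr_Q)(Y^2)\leq1,\qquad\|[\sigma(g)\otimes1,Y]\|_2\to0,\qquad\|Y\|_2\to1,\qquad\|Y-Y^2\|_2\to0 .$$
For the last two assertions, note that $Y$ and $XX^*$ have the same moments.

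By Lemma \ref{gap}, the positive contraction $y:=(\tr\otimes\id)(Y)\in Q$ satisfies $\|Y-1\otimes y\|_2\to0$. Hence $\|1\otimes(y-y^2)\|_2\to0$. The projection $e:=1_{[1/2,1]}(y)$ satisfies $|e-y|\leq2(y-y^2)$, so $\|Y-1\otimes e\|_2\to0$ and $\Tr_Q(e)\to1$. Since $Q$ is a factor of type $\rm II_\infty$, we may enlarge or shrink $e$ slightly and assume that $\Tr_Q(e)=1$. We then have
	$$\|X(1\otimes e)\|_2\to1\quad\text{and}\quad\|X-X(1\otimes e)\|_2\to0 .$$
By \eqref{polar}, there is a partial isometry $W$ with $WW^*=1_M$, $W^*W=1\otimes e$ and $\|W-X\|_2\to0$. Thus $B:=W(\Mat_m\otimes e)W^*$ is a matrix subfactor of $M$, and
	$$\|u(g)-W(\sigma(g)\otimes e)W^*\|_2=\|u(g)W-W(\sigma(g)\otimes1)\|_2\to0 .$$

We have shown that $\pi$ takes values in $\prod_\omega B_i$, where it is identified with $\sigma$ and so is irreducible. Clearly $\prod_\omega(B_i'\cap M)\subset C(\pi)$. For the converse, apply Lemma \ref{gap} to a bounded selfadjoint lift of a selfadjoint element of $C(\pi)$, using the decomposition $M=B_i\otimes(B_i'\cap M)$.
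\end{proof}

\subsection*{A lemma for free group factors}

The second key lemma says that in a free group factor the hypothesis of Lemma \ref{key1} is automatic. The deformation (F4) need not be continuous on the ultrapower, so we let the time depend on $i$ and use the intermediate value theorem.

\begin{lem}\label{key2}
	If $M=\rL(\F_n)$ with $n\in\{2,3,\ldots,\infty\}$, then $\pi$ has a F{\o}lner family.
\end{lem}
\begin{proof}
	Suppose that it has none. Put $\widetilde M:=M*M$ and identify $M$ with the first copy. By Theorem \ref{commutant}, the algebra $\pi(\Gamma)'\cap\widetilde M^\omega$ equals $C(\pi)$ and so is a factor. With $\alpha_t$ as in (F4), define
	$$\Delta_i(t):=\inf_{w\in\cU(\widetilde M)}\ \max_{g\in F}\|u_i(g)-w\alpha_t(u_i(g))w^*\|_2 .$$
Each $\Delta_i$ is continuous on $[0,1]$ and vanishes at $0$.

We claim that $\lim_i\Delta_i(1)=0$. If not, fix $c$ with $0<c<\min(\lim_i\Delta_i(1),1/\kappa)$. For almost every $i$ there is $t_i$ such that $\Delta_i(t_i)=c$. Choose $w_i$ attaining this infimum up to $\varepsilon_i$. Then $\theta:=(\Ad w_i\circ\alpha_{t_i})_\omega$ is an automorphism of $\widetilde M^\omega$, so $\theta\circ\pi$ also has factorial commutant in $\widetilde M^\omega$. Moreover $\max_{g\in F}\|\pi(g)-\theta(\pi(g))\|_2=c$. By Lemma \ref{local rigidity}, the representations $\pi$ and $\theta\circ\pi$ are unitarily conjugate in $\widetilde M^\omega$. This gives $\lim_i\Delta_i(t_i)=0$, which is absurd.

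Hence there are unitaries $w_i\in\widetilde M$ such that $\lim_i\|u_i(g)w_i\alpha_1(u_i(g))^*-w_i\|_2=0$ for $g\in F$, and therefore for all $g\in\Gamma$. The elements $\alpha_1(u_i(g))$ belong to the second copy of $M$. By the second line of \eqref{coarse}, Lemma \ref{vectors} applies to $\eta_i:=w_i$ and yields a F{\o}lner family, a contradiction.
\end{proof}

Putting the two key lemmas together, we obtain the announced description.

\begin{thm}\label{structure}
	Let $M=\rL(\F_n)$ with $n\in\{2,3,\ldots,\infty\}$, and let $\pi$ be a representation of a countable Kazhdan group $\Gamma$ in $M^\omega$ such that $C(\pi)$ is a factor. Then there are matrix subfactors $B_i\subset M$ such that $\pi(\Gamma)\subset\prod_\omega B_i$ and $C(\pi)=\prod_\omega(B_i'\cap M)$. In particular, there are unitaries $a,b\in C(\pi)$ with $\{a,b\}'\cap C(\pi)=\C$.
\end{thm}
\begin{proof}
	The first assertion follows from Lemmas \ref{key1} and \ref{key2}. If $B_i\cong\Mat_{m_i}$, then (F1) gives $B_i'\cap M\cong M^{1/m_i}\cong\rL(\F_{n_i})$, where $n_i=1+m_i^2(n-1)\in\{2,3,\ldots,\infty\}$. Let $a_i,b_i$ be two free generators of this algebra. The constant in (F3) does not depend on $i$, so $a:=(a_i)_\omega$ and $b:=(b_i)_\omega$ have the required property.
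\end{proof}

\section{Proofs of Main Theorem and Corollary}

\begin{proof}[Proof of Main Theorem]
	Choose $\omega$ such that $S^\omega\cong R^\omega$ and $(S*N)^\omega\cong\rL(\F_r)^\omega$, and put $\Gamma:=\SL_3(\Z)$. Let $X\subset S$ be a finite set. Transporting Lemma \ref{hyperfinite} through the first isomorphism, we get a representation $\pi$ of $\Gamma$ in $S^\omega$ such that $C:=\pi(\Gamma)'\cap S^\omega$ is isomorphic to $R^\omega$ and commutes with $X$.

We claim that $\pi$, as a representation in $S^\omega$, has a F{\o}lner family. Otherwise $\pi(\Gamma)'\cap(S*N)^\omega=C$ by Theorem \ref{commutant}. Through the second isomorphism, we obtain a representation of $\Gamma$ in $\rL(\F_r)^\omega$ whose relative commutant is isomorphic to $R^\omega$.

If $r<\infty$, we may reduce to $r=2$. Indeed, put $t:=\sqrt{r-1}$ and take an integer $l\geq t$. Cut the representation $1\otimes\pi$ in $\Mat_l\otimes\rL(\F_r)^\omega$ by a projection of normalized trace $t/l$ in its commutant. By (F1), the result is a representation in $(\rL(\F_r)^\omega)^t\cong\rL(\F_2)^\omega$, and its commutant is $(R^\omega)^t\cong R^\omega$.

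Theorem \ref{structure} now shows that $R^\omega$ contains two unitaries with trivial relative commutant. This is impossible, since by Lemma \ref{hyperfinite} every finite subset of $R^\omega$ commutes with a $\rm II_1$ subfactor. The claim is proved.

By Lemma \ref{key1}, there are matrix subfactors $B_i\subset S$ such that $C=\prod_\omega(B_i'\cap S)$. Since $X$ commutes with $C$, it is contained in $\prod_\omega B_i$ by \eqref{bicommutant}. This means that $\lim_i\|x-E_{B_i}(x)\|_2=0$ for all $x\in X$. As $X$ was arbitrary, $S$ is hyperfinite.
\end{proof}

\begin{proof}[Proof of Corollary]
	By (F2), both $R*R$ and $R*N$ are interpolated free group factors. So if $S*S\equiv R*R$ or $S*N\equiv R*N$, then $S$ is hyperfinite by Main Theorem, and $S\cong R$. The converse is obvious.

Let $\omega$ be a free ultrafilter on $\N$. The factor $R^\omega$ contains $\rL(\F_2)$, so it is not hyperfinite, and Main Theorem gives $R^\omega*R^\omega\not\equiv R*R$. By the L\"owenheim--Skolem theorem \cite{FHS14a}, there is an elementary subfactor $S\subset R^\omega$ with separable predual which contains $\rL(\F_2)$ (see also \cite{FHS14b}). Then $S\equiv R$ and $S\not\cong R$, so $S*S\not\equiv R*R$.
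\end{proof}

\section{Remark on saturated algebras}

The intermediate algebra $M^\omega*N^\omega$ is not merely one possible source of counterexamples to \eqref{problem}. The following routine observation shows that it is the only test one needs. Recall that our ultrapowers are countably saturated \cite{BBHU08,FHS14a}.

\begin{prop}
	The implication \eqref{problem} holds when $M_1,M_2,N_1,N_2$ are countably saturated.
\end{prop}
\begin{proof}
	Consider all isomorphisms $\theta_1*\theta_2\colon A_1*A_2\to B_1*B_2$ of the following kind: $A_j\subset M_j$ and $B_j\subset N_j$ are von Neumann subalgebras with separable predual, and the isomorphism $\theta_j\colon A_j\to B_j$ preserves the values of all formulas, computed in $M_j$ and $N_j$. Since $M_j\equiv N_j$, we may take $A_j=B_j=\C$, so this collection is nonempty.

By saturation, $\theta_j$ extends to a map of the same kind whose domain, or whose range, contains any prescribed countable set. Every element of $M_1*M_2$ lies in a free product of subalgebras of $M_1$ and $M_2$ with separable predual, and likewise for $N_1*N_2$. Our collection is therefore a back-and-forth system. By induction on formulas, its members preserve the values of all formulas, computed in $M_1*M_2$ and $N_1*N_2$. In particular these algebras are elementarily equivalent.
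\end{proof}

Thus the theory of $M^\omega*N^\omega$ depends only on the theories of $M$ and $N$, and any failure of \eqref{problem} produces a pair with $M*N\not\equiv M^\omega*N^\omega$. Corollary says that $M=N=R$ is such a pair. We do not know whether $S*S\equiv R^\omega*R^\omega$ for every non-hyperfinite $S\equiv R$.

\end{document}
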